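\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cJ}{\mathcal J}
\newcommand{\bs}{\backslash}
\newcommand{\eps}{\epsilon}
\newcommand{\hull}{\operatorname{hull}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\head}[1]{\smallskip\noindent{\bf\boldmath #1 }\nopagebreak[4]}
\newcommand{\qed}{\nopagebreak[4]\hfill\rule{2mm}{2.5mm}\bigskip\pagebreak[2]}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}

\title{\bf Geodesic planes in acylindrical hyperbolic manifolds of any dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
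Let $M$ be a geometrically finite, acylindrical hyperbolic manifold of any dimension. We show that a geodesic plane which meets the inner part $M^\circ$ of the convex core is dense in a totally geodesic submanifold that is properly immersed in $M^\circ$. The plane may have any dimension $\ge 2$, and the boundary of the core need not be geodesic. We also classify closed invariant families of such planes. Finally we show that in a quasifuchsian manifold of dimension at least four, a hyperplane is closed or dense in the interior of the core, unless its boundary contains a round sphere of codimension two lying in the limit set.
\end{abstract}

\tableofcontents

\section{Introduction}
\label{sec:intro}

This paper extends the theorem of Ratner and Shah, on the closures of geodesic planes, to acylindrical hyperbolic manifolds of every dimension.

\head{Hyperbolic manifolds.}
Let $M=\Gamma\bs\HH^{d+1}$, $d\ge2$, be a geometrically finite hyperbolic manifold. We write $\Lambda\subset S^d$ for the limit set of $\Gamma$, $\Omega$ for its complement, and $M^*$ for the interior of the convex core of $M$.

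A {\em sphere} will always mean a round sphere $C\subset S^d$ of dimension $m\ge1$. The image of $\hull(C)$ in $M$ is a {\em geodesic plane} $P$, of dimension $m+1$. It is a {\em hyperplane} if $m=d-1$.

\head{Acylindrical manifolds.}
Let $\cE$ be the collection of the closures of the components of $\Omega$. We say $M$ is {\em acylindrical} if distinct components have disjoint closures, and only finitely many have diameter larger than any given $\eps>0$. A convex cocompact 3-manifold which is acylindrical in the topological sense has this property, since its limit set is a Sierpi\'nski curve or the whole sphere. We assume nothing about the shape or the topology of the components, and $\Omega$ may be empty.

A sphere, or the corresponding plane, is {\em crossing} if it is not contained in a single $E\in\cE$. Every plane that meets the open set
\[
 M^\circ=\Gamma\bs\Big(\HH^{d+1}-\bigcup_{E\in\cE}\hull(E)\Big)\subset M^*
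\]
is crossing. When the components of $\Omega$ are round balls, we have $M^\circ=M^*$.

\head{Closures of planes.}
Our main result is:

\begin{theorem}
\label{thm:main}
Let $P$ be a crossing geodesic plane in a geometrically finite, acylindrical hyperbolic manifold $M$. Then there is a geodesic plane $Q\supset P$, possibly equal to $M$, such that $\overline P=\overline Q$ and $Q\cap M^\circ$ is properly immersed in $M^\circ$.
\end{theorem}

Thus the closure of $P$ in $M^\circ$ is a totally geodesic submanifold. For hyperplanes we can replace $M^\circ$ by $M^*$.

\begin{cor}
\label{cor:hyper}
Suppose in addition that each component of $\Omega$ is the interior of a closed topological ball. Then a hyperplane that meets $M^*$ is either closed in $M^*$ or dense in $M$.
\end{cor}

\head{Orbits of spheres.}
Theorem \ref{thm:main} comes from a statement in homogeneous dynamics. Let $G$ be the M\"obius group of $S^d$. The space of $m$-spheres is a homogeneous space for $G$, and the crossing ones form an open subset $\cC^\circ_m$. We write $\cC_m^\circ(\Sigma)$ for the set of those contained in a given sphere $\Sigma$.

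A crossing $\ell$-sphere $\Sigma$ is {\em closed} if $\Gamma\Sigma$ has no accumulation point in $\cC_\ell^\circ$. We regard $S^d$ as closed. Each crossing sphere $C$ lies in a smallest closed sphere $\langle C\rangle$ (\S\ref{sec:closed}).

\begin{theorem}
\label{thm:spheres}
Let $M=\Gamma\bs\HH^{d+1}$ be geometrically finite and acylindrical.
\begin{enumerate}
\item For any $C\in\cC^\circ_m$, the closure of $\Gamma C$ in $\cC_m^\circ$ is $\Gamma\cdot\cC^\circ_m(\langle C\rangle)$.
\item Any closed, $\Gamma$-invariant subset of $\cC^\circ_m$ is a finite union of sets $\Gamma\cdot\cC^\circ_m(\Sigma_i)$, where the spheres $\Sigma_i$ are closed.
\item There are only countably many closed spheres. Each is the smallest sphere containing the limit set of its stabilizer.
\end{enumerate}
\end{theorem}

Let us say a sequence of crossing spheres $C_i$ is {\em escaping} if, for each closed sphere $\Sigma\ne S^d$, only finitely many $C_i$ lie in translates of $\Sigma$. Such sequences fill the whole manifold:

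\begin{theorem}
\label{thm:equi}
If $M$ is as above, and $P_i$ are the planes given by an escaping sequence, then every nonempty open subset of $M$ meets $P_i$ for all large $i$.
\end{theorem}

\head{The quasifuchsian case.}
We say a convex cocompact manifold is {\em quasifuchsian} if $\Omega$ has exactly two components, each with boundary $\Lambda$, and $\Lambda$ is not a round sphere. Bending gives continuous families of examples in every dimension \cite{JM}. In dimension three, planes in such manifolds can have wild closures \cite[App.~A]{MMO1}. In higher dimensions the situation is much better.

\begin{theorem}
\label{thm:qf}
Let $M$ be a quasifuchsian manifold of dimension $d+1\ge4$, and let $P$ be a hyperplane that meets $M^*$. Suppose its boundary $C$ contains no round $(d-2)$-sphere that lies in $\Lambda$. Then $P$ is either closed in $M^*$ or dense in $M$.
\end{theorem}

\head{Remarks.}
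\begin{enumerate}
\item The plane $Q$ in Theorem \ref{thm:main} need not be closed in $M$, even when $d=2$ \cite{Zh}.
\item One can obtain acylindrical manifolds with non-geodesic boundary, in any dimension, by cutting a suitable finite cover of a closed arithmetic manifold along two intersecting geodesic hypersurfaces (cf.~\cite{BHW}).
\item By \cite{LO2}, the hyperplanes excluded in Theorem \ref{thm:qf} are those which contain one of finitely many compact geodesic submanifolds of codimension two. We do not use this fact.
\item Theorem \ref{thm:spheres} has a version for any discrete group that merely contains an acylindrical subgroup; see \S\ref{sec:closed}.
\end{enumerate}

\head{Comparison with earlier work.}
For manifolds of finite volume, Theorem \ref{thm:main} is due to Ratner \cite{Ra} and Shah \cite{Sh}, and Theorem \ref{thm:equi} follows from \cite{MoS}. McMullen, Mohammadi and Oh began the study of the infinite volume case. They proved that planes in a convex cocompact acylindrical 3-manifold are closed or dense in $M^*$, first when the core has geodesic boundary \cite{MMO1} and then in general \cite{MMO2}. Benoist and Oh allowed cusps \cite{BO}, including rank one cusps at which components of $\Omega$ touch; these are not covered here.

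In higher dimensions, Lee and Oh classified the orbit closures of all connected groups generated by unipotents, for convex cocompact manifolds whose core has totally geodesic boundary \cite{LO}. Miller has recently classified invariant measures for planes in the same manifolds \cite{Mi}. To our knowledge, Theorem \ref{thm:main} is the first classification in infinite volume and dimension $\ge4$ that does not require geodesic boundary. Unlike \cite{LO}, we say nothing about horocycles or about planes confined to an end.

\head{Discussion of the proofs.}
Two difficulties arise in passing from \cite{MMO2} to higher dimensions. The theory of the bending lamination is no longer available. In addition a plane can accumulate on closed submanifolds of intermediate dimension.

We avoid the first difficulty in \S\ref{sec:robust}. There we show that one can zoom in on a crossing sphere, in many independent ways, so that it remains uniformly crossing at every scale. Thus we never need to analyze a plane that supports the convex core. This construction replaces the Cantor sets of positive modulus in \cite{MMO2}. It uses the same separation property of $\Omega$, and it produces measures that decay in the sense of \cite{KLW}.

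In \S\ref{sec:thick} we show that a closed invariant set $Y$ of $m$-spheres, with enough recurrence and a non-isolated member, contains a continuous family of parallel spheres. This is the polynomial divergence argument of Margulis \cite{Ma}, with thick recurrence as in \cite{MMO1}.

The second difficulty is handled in \S\ref{sec:avoid}. We find a compact set with thick recurrence that misses all proper closed spheres at once, and we show that $Y$ has a non-isolated member outside of them. We use height functions of the type found in \cite{EMMoz}, \cite{EMM} and \cite{MO}. They play the role of the avoidance theorems of \cite{DM} and \cite{LO}.

The parallel spheres then sweep out a sphere of dimension $m+1$ that lies in no proper closed sphere. In \S\ref{sec:proof} we conclude by induction on the codimension. Neither Ratner's theorem nor a classification of unipotent orbits is used. Theorem \ref{thm:qf} is proved in \S\ref{sec:qf}.

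\head{Question.}
Are the hyperplanes excluded from Theorem \ref{thm:qf} also closed or dense? A positive answer would give the full dichotomy for hyperplanes in quasifuchsian manifolds of dimension $\ge4$.

\section{Spheres and frames}
\label{sec:frames}

In this section we fix notation and record a criterion for density.

\head{Frames.}
We identify $S^d$ with $\R^d\cup\{\infty\}$, and $\HH^{d+1}$ with the upper half space, and put $o=(0,1)$. Affine subspaces are regarded as spheres through $\infty$. The span of the first $m$ coordinates is $\R^m$, its closed unit ball is $B^m$, and $z=z^\parallel+z^\perp$ is the splitting along $\R^m$ and its orthogonal complement. We write $n_t(z)=z+t$.

A {\em frame} is an element $g$ of $G$, or its image in $\Gamma\bs G$. It has a {\em base point} $g(o)$, and it determines the spheres
\[
 S_m(g)=g(\R^m\cup\{\infty\}).
\]

\head{Round polynomials.}
A {\em round polynomial} on $\R^m$ is one of the form
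\[
 f(z)=p_0+p_1\cdot z+p_2|z|^2 .
\]
We set $\|f\|=\max(|p_0|,|p_1|,|p_2|)$. If $f\ne0$, its zeros lie in a sphere or an affine subspace of codimension one. The function $f$ is $21\|f\|$-Lipschitz on $8B^m$, and
\begin{equation}
\label{eq:21}
 \|f\|/21\le\|f(s+\cdot)\|\le21\|f\|\quad\text{for }|s|\le4 .
\end{equation}

The group $G$ acts on the round polynomials on $\R^d$ by $f^g(z)=f(gz)/|g'(z)|$, preserving the form $q(f)=|p_1|^2-4p_0p_2$. Those which vanish on a sphere $\Sigma$ form a subspace $I(\Sigma)$ on which $q$ is positive definite. (Vanishing at $\infty$ means $p_2=0$.) Spheres converge exactly when these subspaces do.

\head{Generic points.}
The next lemma is a version of \cite[Cor.~4.2]{MMO1}.

\begin{lemma}
\label{lem:generic}
Let $\Gamma\subset G$ be a discrete group whose limit set $\Lambda$ lies in no proper subsphere of $S^d$. Then there is a dense set of points $\xi\in\Lambda$ with the following property. For any $m$-sphere $S$ through $\xi$, the closure of $\Gamma S$ contains every $m$-sphere that meets $\Lambda$ in at least two points.
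\end{lemma}

\head{Proof.}
We may assume $\Gamma$ lies in the identity component $G_0$ of $G$; it is Zariski dense there. Let $a_t(z)=e^{-t}z$. By \cite{GR}, \cite{MS}, right multiplication by $a_t$ is topologically mixing on
\[
 X=\Gamma\bs\{g\in G_0: g(0),g(\infty)\in\Lambda\}.
\]
So there is a $g$ such that $\Gamma ga_t$ accumulates at every point of $X$ as $t\to+\infty$. Let $\xi=g(0)$.

Any $m$-sphere through $\xi$ has the form $S_m(gkn)$, where $k$ is a rotation, $n(0)=0$ and $n'(0)=\id$. We have $gkna_t=ga_tk\,(a_{-t}na_t)$, and the last factor tends to the identity. Since $Xk=X$, these frames also accumulate at every point of $X$. This gives the required property for $\xi$, and hence for the dense set $\Gamma\xi$.
\qed

We call these points of $\Lambda$ {\em generic}.

\section{Robust frames}
\label{sec:robust}

In this section $M$ is geometrically finite and acylindrical. The theorem below contains all the geometric information we will need about $M$. Given $b>1$, we write
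\[
 h_u(z)=u+z/b .
\]

\begin{theorem}
\label{thm:robust}
There is a $c>0$ such that, for arbitrarily large values of $b$, we can find closed $\Gamma$-invariant sets $R_1\subset\cdots\subset R_d\subset G$ with the following properties.
\begin{enumerate}
\item[(R1)] The set $\Gamma\bs R_m$ is compact, and $S_m(g)$ is crossing for $g\in R_m$. Moreover $R_mk=R_m$ for each orthogonal map $k$ that fixes $\R^m$ pointwise.
\item[(R2)] If $S_m(g)$ is crossing, then there are maps $h(z)=u+rz$, with $u\in\R^m$ and $r>0$ arbitrarily small, such that $gh$ is in the interior of $R_m$.
\item[(R3)] For each $g\in R_m$ there is a finitely supported probability measure $\theta_g$ on $\{u\in3B^m:gh_u\in R_m\}$, such that
\[
 \theta_g\{u:|f(u)|\le c\|f\|\}\le10^{-3}
\]
for every round polynomial $f\neq0$ on $\R^m$.
\end{enumerate}
\end{theorem}

The frames in $R_m$ will be called {\em robust}.

We use the following description of geometric finiteness \cite{Bo}. There is an invariant family of disjoint horoballs, based at the parabolic points and falling into finitely many orbits. For any $r$ and $D$, the set of points within distance $r$ of $\hull(\Lambda)$, and of depth at most $D$ in these horoballs, is compact modulo $\Gamma$. The stabilizer of a parabolic point $p$ acts cocompactly on $\Lambda-\{p\}$.

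\head{Separation.}
For $E\in\cE$ and $g\in G$, let $E_g=g^{-1}(E)\cap\R^d$. Distances and diameters of these sets are Euclidean.

\begin{lemma}
\label{lem:sep}
There is a $\delta\in(0,1]$ such that for all $g\in G$ and all $E\ne E'$ in $\cE$,
\[
 \operatorname{dist}(E_g,E'_g)\ge\delta\min(\diam E_g,\diam E'_g).
\]
\end{lemma}

\head{Proof.}
Otherwise there are frames $g_i$ and pairs $E_i\neq E_i'$, whose preimages under $g_i$ have diameter at least $1$ and both come within $1/i$ of the origin. A connected set that meets two members of $\cE$ must meet $\Lambda$. So $g_i^{-1}\Lambda$ meets both the ball $|z|\le1/i$ and the sphere $|z|=1/4$. Hence the base points $g_i(o)$ are at a bounded distance from $\hull(\Lambda)$. Seen from these points, $E_i$ and $E_i'$ have visual diameter bounded below.

The base points cannot go deep into a cusp. To see this, place a parabolic point at $\infty$. Any member of $\cE$ not containing $\infty$ can be moved, by the stabilizer of $\infty$, to meet a fixed compact subset of $\R^d$. Only finitely many members meeting that set have diameter greater than $1$. So the members not containing $\infty$ have bounded Euclidean diameter, and they all look small from a point high in the horoball. But one of $E_i,E_i'$ omits $\infty$.

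We may therefore assume the $g_i$ are bounded in $G$. Then only finitely many pairs $(E_i,E_i')$ occur. Since $E_i$ and $E_i'$ are disjoint, their distance cannot tend to zero.
\qed

\head{Shadows.}
Put $\eps=\delta/10$, and let $\kappa$ be $\eps$ or $2\eps$. Fix $m$ and a frame $g$. We say a closed ball of radius $r$ in $\R^m$ is {\em $\kappa$-shadowed} by $E\in\cE$ if each of its points is at distance less than $\kappa r$ from $E_g$. The frame $g$ is {\em $\kappa$-spread} if $B^m$ is not $\kappa$-shadowed by any $E$.

The $\kappa$-spread frames form a closed set, and their $m$-spheres are crossing. Every frame close enough to a $2\eps$-spread frame is $\eps$-spread.

\begin{lemma}
\label{lem:shadow}
\begin{enumerate}
\item A ball is $\kappa$-shadowed by at most one $E$, and $E$ is a locally constant function of the center and the radius.
\item If $S_m(g)$ is crossing, then $gh$ is $\kappa$-spread for some $h(z)=u+rz$ with $u\in\R^m$.
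\item The base point of a $\kappa$-spread frame is at a bounded distance from $\hull(\Lambda)$.
\end{enumerate}
\end{lemma}

\head{Proof.}
Suppose two intersecting balls, of radii $r\le r'\le2r$, are shadowed by $E$ and $E'$. Then $E_g$ and $E_g'$ have diameter at least $r$, and their distance is less than $3\kappa r<\delta r$. So $E=E'$. This gives (1).

If (2) fails, then every ball in $\R^m$ is shadowed, and by (1) always by the same $E$. Letting the radius tend to zero, we get $S_m(g)\subset E$, which is absurd.

For (3), suppose $g^{-1}\Lambda\cap2B^d$ lies in a ball of radius $\eps/2$. The rest of $2B^d$ is connected, so it lies in a single $E_g$, and $E$ shadows $B^m$. Thus for a spread frame, $g^{-1}\Lambda\cap2B^d$ has diameter at least $\eps/2$, and (3) follows.
\qed

Given $b_0>1$, we say $u\in2B^m$ is a {\em child} of $g$ if the ball of radius $1/b_0$ about $u$ is not $\kappa$-shadowed. Equivalently, the frame $z\mapsto g(u+z/b_0)$ is $\kappa$-spread. The key point is that children are plentiful in all directions.

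\begin{lemma}
\label{lem:children}
Let $c_0=\eps/10$ and $b_0\ge100/c_0$. Then the children of a $\kappa$-spread frame do not all lie within distance $c_0$ of an affine hyperplane $\Pi\subset\R^m$.
\end{lemma}

\head{Proof.}
Suppose they do. The points of $2B^m$ at distance more than $c_0$ from $\Pi$ form at most two convex sets $K_\pm$. By Lemma \ref{lem:shadow}(1), each of them lies within $\kappa/b_0$ of a single set $(E_\pm)_g$.

If $\Pi$ misses $\frac32B^m$, then $B^m$ lies in one of $K_\pm$, so it is shadowed. If $\Pi$ meets $\frac32B^m$, then the sets $(E_\pm)_g$ have diameter at least $1/4$, and their distance is at most $3c_0<\delta/4$. So $E_+=E_-$. Then $B^m$ lies within $2c_0<\kappa$ of this set, and again it is shadowed. This contradicts the assumption that $g$ is spread.
\qed

\begin{lemma}
\label{lem:measure}
Fix $b_0\ge100/c_0$. There is a $c>0$ such that for all large powers $b=b_0^n$, the following holds. For each $\kappa$-spread frame $g$, there is a finitely supported probability measure on $\{u\in3B^m: gh_u\text{ is $\kappa$-spread}\}$ which gives mass at most $10^{-4}$ to every set $\{|f|\le c\|f\|\}$, $f\ne0$ round.
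\end{lemma}

\head{Proof.}
There is an $N$, depending only on $c_0$ and $d$, such that we can choose $N$ children of $g$ (with repetition) which are $c_0/2$-dense in the set of all children. By Lemma \ref{lem:children}, any affine hyperplane is at distance at least $c_0/2$ from one of them. Repeating this choice for each child, we obtain a {\em tree}: a family of points $u_w\in2B^m$, indexed by the finite words $w$ in $N$ letters, in which each set of siblings has the property just stated.

The space of all trees is compact. To a tree $T$ we attach the law $\mu_T$ of
\[
 \sum_{k\ge1}b_0^{1-k}u_{w_1\ldots w_k}\in3B^m ,
\]
where the letters $w_k$ are independent and uniform. It depends continuously on $T$.

Let $Z$ be the zero set of a round polynomial $f\ne0$. In the coordinates of any sufficiently deep vertex, $Z\cap3B^m$ lies within $c_0/4$ of a hyperplane. The limit points below a child lie within $3/b_0<c_0/4$ of it. So each deep vertex has a child with no limit point in $Z$, and hence $\mu_T(Z)=0$.

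By compactness there is a $c>0$ such that $\mu_T\{|f|\le2c\|f\|\}\le10^{-4}$ for all $T$ and all $f\ne0$. Truncating the sum at $k=n$ moves each point by at most $3/b$. For $b$ large, the law of the truncated sum is the required measure.
\qed

\head{Proof of Theorem \ref{thm:robust}.}
Choose $b_0$, $c$ and $b$ as above, valid for all $m$. Choose $D$ greater than the hyperbolic distance from $o$ to $h_u(o)$, for all $|u|\le3$. Let $R_m$ be the set of frames which are $\eps$-spread in dimension $m$, and whose base points have depth at most $D$ in the horoballs. Then $R_m\subset R_{m+1}$, and (R1) follows from Lemma \ref{lem:shadow}(3).

For (R3), let $g\in R_m$. If $gh_u(o)$ has depth more than $D$ in a horoball, then that horoball contains $g(o)$. So only one horoball is involved. In the coordinates given by $g$, its points of depth more than $D$ form an open horoball that omits $o$. If it contains $(u,1/b)$, it is based at some $p\in\R^d$, and
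\[
 |u-p|^2<(|p|^2+1)/b .
\]
For $b$ large, these $u\in3B^m$ lie in a ball of radius $O(b^{-1/2})$. Such a ball has mass at most $10^{-4}$ for the measure of Lemma \ref{lem:measure}, since it lies close to a hyperplane. Discard these $u$ and normalize to obtain $\theta_g$.

For (R2), use Lemma \ref{lem:shadow}(2) to get a $2\eps$-spread frame, and construct a tree below it with $\kappa=2\eps$. The measure $\mu_T$ has no atoms, so some branch converges to a point that is not parabolic. Consider the frames on this branch at levels divisible by $n$. If their depths were eventually all at least $D$, they would stay in one horoball and converge to its base. So infinitely many have depth less than $D$, and these are interior points of $R_m$.
\qed

\head{Choice of constants.}
Define $\alpha>0$ by $b^\alpha=30$. We fix $b$ so large that
\begin{equation}
\label{eq:b}
 b\ge10^4/c\quad\text{and}\quad(bc)^{-\alpha}+10^{-3}(21b)^\alpha\le1/10 .
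\end{equation}
This is possible, since the last sum tends to $1/30+3/100$ as $b\to\infty$.

\section{Closed spheres}
\label{sec:closed}

In this section we prove Theorem \ref{thm:spheres}(3), and show that our setting is preserved on passing to a closed sphere.

\head{Crossing structures.}
For acylindrical $M$, the class of crossing spheres is $\Gamma$-invariant, and a sphere containing a crossing sphere is crossing. The class is also open, because only finitely many $E\in\cE$ are large.

A {\em crossing structure} for a discrete group $\Gamma\subset G$ consists of a nonempty class of spheres with these three properties, together with sets $R_m$ as in Theorem \ref{thm:robust} satisfying (\ref{eq:b}). From here through Theorem \ref{thm:key}, we use only that $\Gamma$ has a crossing structure.

For example, if $\Gamma$ is any discrete group containing a geometrically finite acylindrical group $\Gamma_0$, then the $\Gamma$-translates of the crossing spheres and robust frames of $\Gamma_0$ form such a structure. So Theorem \ref{thm:spheres} holds for this class of spheres as well.

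\head{Paths.}
A {\em path} in $R_m$ is a sequence of frames $gh_{u_1}\cdots h_{u_n}\in R_m$, with $u_i\in3B^m$. They all have the same $m$-sphere. We have
\begin{equation}
\label{eq:path}
 h_{u_1}\cdots h_{u_n}(z)=s+b^{-n}z,\qquad|s|\le4,\quad|s-u_1|\le4/b .
\end{equation}

\begin{lemma}
\label{lem:span}
A crossing sphere $S$ contains at least three points of $\Lambda$, and $S\cap\Lambda$ lies in no proper subsphere of $S$.
\end{lemma}

\head{Proof.}
Write $S=S_m(g)$ with $g\in R_m$, and let $f\ne0$ be a round polynomial on $\R^m$. By (R3) there is an infinite path from $g$ with $|f(u_1)|>c\|f\|$. Its base points stay a bounded distance from $\Gamma o$, so they converge to a point $g(s)\in\Lambda$. By (\ref{eq:path}) and (\ref{eq:b}), $f(s)\ne0$.
\qed

In particular, Lemma \ref{lem:generic} applies to $\Gamma$ when $d\ge2$.

\begin{prop}
\label{prop:closed}
Let $\Sigma$ be a closed sphere, and let $\Gamma_\Sigma$ be the group of M\"obius transformations of $\Sigma$ induced by its stabilizer in $\Gamma$.
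\begin{enumerate}
\item If spheres $S_i\subset\gamma_i\Sigma$, $\gamma_i\in\Gamma$, converge to a crossing sphere, then only finitely many distinct spheres $\gamma_i\Sigma$ occur.
\item If $\Sigma'$ is closed and $\Sigma\cap\Sigma'$ is a crossing sphere, then $\Sigma\cap\Sigma'$ is closed.
\item The crossing subspheres of $\Sigma$ belong to a crossing structure for $\Gamma_\Sigma$. Such a subsphere is closed for $\Gamma_\Sigma$ if and only if it is closed for $\Gamma$.
\end{enumerate}
\end{prop}

\head{Proof.}
In (1), any subsequence of $\gamma_i\Sigma$ has a further subsequence converging to a sphere that contains $\lim S_i$. The limit is crossing, so that subsequence is eventually constant. Part (2) follows by applying (1) to both $\Sigma$ and $\Sigma'$.

For (3), normalize so that $\Sigma=\R^\ell\cup\{\infty\}$. Its stabilizer in $G$ is $G_\Sigma\times{\rm O}(d-\ell)$, where $G_\Sigma$ is the M\"obius group of $\Sigma$. Thus $\Gamma_\Sigma$ is discrete. By (R1), it preserves the sets $R_m\cap G_\Sigma$, $m\le\ell$. These sets clearly satisfy (R2) and (R3).

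To check compactness, let $g_i\in R_m\cap G_\Sigma$. Pass to a subsequence and choose $\gamma_i\in\Gamma$ so that $\gamma_ig_i$ converges. By (1) we may assume $\gamma_i\Sigma$ is constant. Then $\gamma_1^{-1}\gamma_i$ stabilizes $\Sigma$, so $g_i$ converges modulo $\Gamma_\Sigma$. The same argument shows that if $\Gamma S$ accumulates at a crossing sphere, for some $S\subset\Sigma$, then so does $\Gamma_\Sigma S$.
\qed

By (2), each crossing sphere $C$ lies in a smallest closed sphere $\langle C\rangle$.

\head{Proof of Theorem \ref{thm:spheres}(3).}
By Lemma \ref{lem:span}, applied to $\Gamma_\Sigma$, a closed sphere $\Sigma$ is the smallest sphere containing the limit set of $\Gamma_\Sigma$, and this group is nonelementary. Hence $\Sigma$ is determined by finitely many fixed points of loxodromic elements of $\Gamma$. There are only countably many such points.
\qed

\section{Thick sets and parallel spheres}
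\label{sec:thick}

In this section we use recurrence to produce continuous families of spheres. Here $\Gamma$ is any discrete group, and $b\ge10^4/c$.

\head{Thick sets.}
A nonempty compact set $W\subset\Gamma\bs G$ is {\em $j$-thick} if for each $x\in W$:
\begin{enumerate}
\item[(T1)] we have $x=x'h_u$ for some $x'\in W$ and $u\in3B^j$; and
\item[(T2)] for each round polynomial $f$ on $\R^j$, there is a $u\in3B^j$ with $xh_u\in W$ and $|f(u)|\ge c\|f\|$.
\end{enumerate}

Fix $1\le j\le m<d$, and a closed, $\Gamma$-invariant set $Y$ of $m$-spheres. For $x=\Gamma g$, let
\[
 V(x)=\{v\in(\R^m)^\perp:\ g(\R^m+v)\in Y\}.
\]
This is a closed set, and for $t,u\in\R^m$ we have
\begin{equation}
\label{eq:V}
 V(xn_t)=V(x),\qquad V(xh_u)=b\,V(x).
\end{equation}
For any set $T$, the condition $V(x)\supset T$ is closed in $x$.

\begin{theorem}
\label{thm:segment}
Let $W$ be a $j$-thick set of frames whose $m$-spheres belong to $Y$. Suppose that for some $\Gamma g\in W$, the sphere $S_m(g)$ is a limit of spheres in $Y$ that do not contain $S_j(g)$.

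Then for any $\eta>0$ there is an $x\in W$ such that $V(x)$ contains a nondegenerate segment, lying on a line through $0$ and within distance $\eta$ of $0$.
\end{theorem}

We begin with two facts about the returns of $xn_t$ to $W$.

\begin{lemma}
\label{lem:returns}
Let $x\in W$, let $f\ne0$ be a round polynomial on $\R^j$, and let $\eta>0$. Given positive numbers $r_i\to0$, there are $t_i\in\R^j$ with $xn_{t_i}\in W$ such that, along a subsequence,
\[
 r_it_i\to\sigma,\qquad|\sigma|\le\eta,\qquad f(\sigma)\ne0 .
\]
\end{lemma}

\head{Proof.}
Let $p$ be a round polynomial on $\R^j$, and let $n\ge1$. By (T1), $x=x'h$, where $x'\in W$ and $h(z)=s+b^{-n}z$, $|s|\le4$. Apply (T2) to $x'$ and $p(\cdot-s)$, and then take $n-1$ further steps in $W$. We reach a frame $x'h'\in W$ with $h'(z)=s'+b^{-n}z$. By (\ref{eq:21}) and (\ref{eq:path}),
\[
 |p(s'-s)|\ge(c/21-84/b)\|p\|\ge c\|p\|/42 .
\]
Moreover $x'h'=xn_t$, with $t=b^n(s'-s)$.

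Now choose $n=n_i$ so that $\tau_i=b^{n_i}r_i\in(\eta/8b,\eta/8]$, and take $p(z)=f(\tau_iz)$. Then $|r_it_i|\le\eta$, and $|f(r_it_i)|$ is bounded below.
\qed

Taking $f=|z|^2$, we see that $xn_t\in W$ for an unbounded set of $t\in\R^j$.

\begin{lemma}
\label{lem:marked}
Suppose $\Gamma g\in W$, $t_i\to\infty$, and $\gamma_ign_{t_i}$ converges, where $\gamma_i\in\Gamma$. Then the sequence $\gamma_ig(\infty)$ takes each value only finitely often.
\end{lemma}

\head{Proof.}
Otherwise we may assume the maps $\phi_i=g^{-1}\gamma_1^{-1}\gamma_ig$ all fix $\infty$. Since $\phi_in_{t_i}$ converges, they are similarities whose ratios are bounded above and below, and infinitely many of them are distinct.

Take $N$ distinct ones. By (T1) we have $\Gamma gh^{-1}\in W$ for maps $h(z)=s+b^{-n}z$ with $|s|\le4$ and $n$ arbitrarily large. For large $n$, the $N$ elements $h\phi_ih^{-1}$ lie in a compact subset of $G$ that is independent of $N$. They belong to the conjugate of $\Gamma$ by $gh^{-1}$. Since $\Gamma$ is discrete and $W$ is compact, $N$ is bounded. This is a contradiction.
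\qed

\head{Proof of Theorem \ref{thm:segment}.}
We pass to subsequences freely. Note that $0\in V(x)$ for all $x\in W$.

\head{1. We have $V(x_0)\ne\{0\}$ for some $x_0\in W$.}
In the coordinates given by $g$, the spheres of $Y$ tending to $S_m(g)$ have equations
\[
 z^\perp=p_0+p_1z^\parallel+|z|^2p_2 .
\]
Here the vectors $p_0,p_2$ and the linear map $p_1$ depend on $i$ and tend to zero. Let $p_1'$ be the restriction of $p_1$ to $\R^j$, and let $r_i=\max(\|p_1'\|,|p_2|^{1/2})$.

Suppose $r_i>0$ for all $i$. We may assume $p_1'/r_i\to A_0$ and $p_2/r_i^2\to w$, where $(A_0,w)\ne0$. By Lemma \ref{lem:returns}, there are $t_i\in\R^j$ with $\Gamma gn_{t_i}\to x_0\in W$ and $r_it_i\to\sigma$, such that
\[
 v=A_0\sigma+|\sigma|^2w\ne0 .
\]
Substituting $z=t_i+\zeta$, the equations converge to $\zeta^\perp=v$. Hence $v\in V(x_0)$.

Suppose instead that $r_i=0$ for all $i$. Then $p_0\ne0$, since the spheres do not contain $S_j(g)$. Take $n$ steps in $W$ from $\Gamma g$, where $1\le b^n|p_0|<b$. In the new frame the equation is $\zeta^\perp=b^np_0+p_1\zeta^\parallel$. Passing to the limit, we again find $x_0\in W$ with $V(x_0)\neq\{0\}$.

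\head{2. A maximal frame.}
By compactness and Zorn's lemma, there is a $y\in W$ such that $V=V(y)$ contains $V(x_0)$ and is maximal among the sets $V(x)$, $x\in W$. By (\ref{eq:V}) and maximality,
\[
 Z=\{x\in W:V(x)=V\}
\]
is compact, and it contains every frame $xn_t\in W$ with $x\in Z$ and $t\in\R^j$.

\head{3. Self-maps of $V$.}
We show there are maps $\phi(v)=\lambda v+v_0$, different from the identity but arbitrarily close to it, with $\phi(V)\subset V$.

Apply Lemma \ref{lem:marked} to an unbounded sequence of returns of $y$. We obtain frames $g_i\to g$, all projecting into $Z$, with $g_i(\infty)\ne g(\infty)$. The maps $k_i=g_i^{-1}g$ tend to the identity and do not fix $\infty$. Dropping the index, we can write
\[
 k(z)=e+\lambda\,O\,\frac{z+|z|^2\beta}{N(z)},\qquad N(z)=1+2\beta\cdot z+|\beta|^2|z|^2 ,
\]
where $e\to0$, $\lambda\to1$, the rotation $O$ tends to the identity, and $0\ne\beta\to0$. Let $Az=(Oz)^\perp$. For $v\in V$, the sphere $g_i(\R^m+v)$ belongs to $Y$. In the coordinates given by $g$, its equation is $k(z)^\perp=v$, that is,
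\begin{equation}
\label{eq:drift}
 \lambda\,(Az+|z|^2A\beta)=(v-e^\perp)\,N(z).
\end{equation}

Let $A'$ be the restriction of $A$ to $\R^j$, and put
\[
 r_i=\max(|\beta|,\|A'\|,|A\beta|^{1/2}).
\]
Then $0<r_i\to0$. We may assume $\beta/r_i\to\beta_0$, $A'/r_i\to A_0$ and $A\beta/r_i^2\to w$, with $(\beta_0,A_0,w)\ne0$. For $\sigma\in\R^j$, define
\[
 \phi_\sigma(v)=(1+2\beta_0\cdot\sigma+|\beta_0|^2|\sigma|^2)\,v-A_0\sigma-|\sigma|^2w .
\]
The coefficients of $\phi_\sigma-\id$ are round polynomials in $\sigma$. They vanish at $\sigma=0$, and at least one of them is nonzero.

By Lemma \ref{lem:returns}, there are $t_i\in\R^j$ with $\Gamma gn_{t_i}\to x\in Z$ and $r_it_i\to\sigma$, where $\phi_\sigma\ne\id$ and $\sigma$ is as small as we like. Substitute $z=t_i+\zeta$ in (\ref{eq:drift}). The equations converge, coefficient by coefficient, to $\zeta^\perp=\phi_\sigma(v)$. Hence $\phi_\sigma(V)\subset V(x)=V$.

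\head{4. Conclusion.}
Taking limits of powers of these maps, we find a nontrivial one-parameter semigroup of translations, or of homotheties with a common center, that maps $V$ into itself. If it moves $0$, consider the orbit of $0$. If it fixes $0$, consider the orbit of a nonzero point of $V$. In both cases $V(y)$ contains a nondegenerate segment on a line through $0$. By (T1) and (\ref{eq:V}), for each $n$ there is an $x\in W$ with $V(x)=b^{-n}V(y)$. This completes the proof.
\qed

\section{Avoiding closed spheres}
\label{sec:avoid}

Let $\Gamma$ be a group with a crossing structure. We call a closed sphere {\em singular} if it is not $S^d$. A crossing sphere is {\em regular} if it lies in no singular sphere. The two results of this section provide the hypotheses of Theorem \ref{thm:segment} within the class of regular spheres.

\begin{theorem}
\label{thm:thick}
Suppose $g\in R_m$ and $S_m(g)$ is regular. Then there are an infinite path from $g$, and an $m$-thick set $W$ containing all its accumulation points in $\Gamma\bs G$, such that $S_m(x)$ is regular for every $x\in W$.
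\end{theorem}

For a sequence of $m$-spheres $S_i$, let $\limsup\Gamma S_i$ be the set of limits of sequences $\gamma_nS_{i_n}$ with $\gamma_n\in\Gamma$ and $i_n\to\infty$. It is closed and $\Gamma$-invariant.

\begin{theorem}
\label{thm:exit}
Let $S_i$ be an escaping sequence of $m$-spheres, with $m<d$. Then $Y=\limsup\Gamma S_i$ contains a regular sphere which is not an isolated point of $Y$.
\end{theorem}

\head{Distance to a sphere.}
Fix $m$. For a frame $g$ and a sphere $\Sigma\ne S^d$, let
\[
 \rho(g,\Sigma)=\max\{\,\|f^g|_{\R^m}\|\ :\ f\in I(\Sigma),\ q(f)=1\}.
\]
This function is continuous, and $\rho(\gamma g,\gamma\Sigma)=\rho(g,\Sigma)$. It vanishes exactly when $S_m(g)\subset\Sigma$.

Since $f^{h_u}(z)=bf(u+z/b)$, equation (\ref{eq:21}) gives
\begin{equation}
\label{eq:rho1}
 \rho(g,\Sigma)/21b\le\rho(gh_u,\Sigma)\le21b\,\rho(g,\Sigma)\quad\text{for }u\in3B^m .
\end{equation}
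The constant term of $f^{h_u}$ is $bf(u)$. So applying (R3) to a polynomial that achieves the maximum, we get
\begin{equation}
\label{eq:rho2}
 \theta_g\{u:\rho(gh_u,\Sigma)\ge bc\,\rho(g,\Sigma)\}\ge1-10^{-3}\quad\text{for }g\in R_m .
\end{equation}

\begin{lemma}
\label{lem:finite}
There is a $\rho_0>0$ with the following property. For any singular $\Sigma$ and any compact $K\subset R_m$, only finitely many $\Sigma'\in\Gamma\Sigma$ satisfy $\rho(g,\Sigma')\le\rho_0$ for some $g\in K$.
\end{lemma}

\head{Proof.}
It suffices to treat one $K$ with $\Gamma K=R_m$. If $\rho(g,\Sigma')\le1$, and $f\in I(\Sigma')$ has $q(f)=1$, then $f^g$ has $|p_0|,|p_2|\le1$, and hence $|p_1|^2\le5$. So for $\rho_0\le1$, the spheres $\Sigma'$ with $\rho(g,\Sigma')\le\rho_0$ for some $g\in K$ form a compact family. As $\rho_0\to0$, these families decrease to a family of spheres containing some $S_m(g)$, $g\in K$. Since crossing is an open condition, for small $\rho_0$ we have a compact family of crossing spheres. It contains only finitely many translates of a closed sphere.
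\qed

\head{Heights.}
For $\Sigma$ singular and $g\in R_m$, put
\[
 F_\Sigma(g)=\sum_{\Sigma'\in\Gamma\Sigma,\ \rho(g,\Sigma')<\rho_0}\rho(g,\Sigma')^{-\alpha}.
\]
The number of terms is bounded. The function $F_\Sigma$ is $\Gamma$-invariant and lower semicontinuous, and it is infinite exactly when $S_m(g)$ lies in a translate of $\Sigma$. Near a frame where it is finite, it is bounded.

There is a constant $B_\Sigma$ such that
\begin{equation}
\label{eq:height}
 \int F_\Sigma(gh_u)\,d\theta_g(u)\le F_\Sigma(g)/10+B_\Sigma .
\end{equation}
Indeed, for the terms already present in $F_\Sigma(g)$, this follows from (\ref{eq:rho1}), (\ref{eq:rho2}) and (\ref{eq:b}). Each new term is at most $(21b/\rho_0)^\alpha$, by (\ref{eq:rho1}).

Let $\cJ$ be a set of orbits of singular spheres; it is countable. A {\em height} for $\cJ$ is a function
\[
 F=\sum_{\cJ}c_\Sigma F_\Sigma,\quad\text{where }c_\Sigma>0\text{ and }\sum_{\cJ}c_\Sigma B_\Sigma\le1 .
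\]
The set $R(F)=\{g\in R_m:F(g)\le10\}$ is compact modulo $\Gamma$. None of its $m$-spheres lies in a member of an orbit in $\cJ$. For $g\in R(F)$, the mean of $F(gh_u)$ is at most $2$, by (\ref{eq:height}). Hence
\begin{equation}
\label{eq:stay}
 \theta_g\{u:gh_u\in R(F)\}\ge4/5 .
\end{equation}

Let $W(F)\subset\Gamma\bs R(F)$ be the set of frames at which a path in $R(F)$, infinite in the past, terminates. It is compact, and it contains all accumulation points of any infinite forward path in $R(F)$. If it is nonempty then it is $m$-thick, by (\ref{eq:stay}) and (R3).

\head{Proof of Theorem \ref{thm:thick}.}
Let $\cJ$ consist of all singular orbits. Each $F_\Sigma(g)$ is finite, so we can choose a height with $F(g)\le1$. By (\ref{eq:stay}) there is an infinite path from $g$ in $R(F)$. Take $W=W(F)$.
\qed

\head{Proof of Theorem \ref{thm:exit}.}
By (R1) and (R2), $Y$ contains a crossing sphere.

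Suppose first that all crossing spheres in $Y$ are regular, and let $S$ be one of them. Since $m<d$, $S$ is not closed. So $\Gamma S$ accumulates at a crossing sphere, which has the required properties.

Otherwise, choose a crossing sphere $S\in Y$ such that $\Sigma=\langle S\rangle$ is singular and has the largest possible dimension. The idea is to follow the spheres that approximate $S$ until they move away from $\Sigma$.

\head{1. Choice of a height.}
By (R2), $S=S_m(g)$ with $g$ in the interior of $R_m$. After passing to a subsequence, there are frames $g_i\to g$ in $R_m$ such that $S_m(g_i)\in\Gamma S_i$. Since the sequence is escaping, we may assume
\[
 0<\rho(g_i,\Sigma)\to0 .
\]

Let $\cJ$ be the set of singular orbits in which no member contains $S$. It includes all singular orbits of dimension less than $\dim\Sigma$. For $\Sigma'$ in $\cJ$, the function $F_{\Sigma'}$ is bounded near $g$ by some constant $L_{\Sigma'}$. Choose a height $F$ for $\cJ$ with $\sum c_{\Sigma'}L_{\Sigma'}\le1$.

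Let $F_i$ be the part of this sum given by the $\Sigma'$ with $F_{\Sigma'}(g_i)\le L_{\Sigma'}$. Then $F_i$ is a height, and $g_i\in R(F_i)$. Each term of $F$ occurs in $F_i$ for all large $i$. So by semicontinuity, any limit of frames in $R(F_i)$, as $i\to\infty$, lies in $R(F)$.

There is a $\rho_1>0$, with $21b\rho_1\le\rho_0$, such that:
\begin{quote}
$(*)$ for each $g'\in R(F)$, at most one $\Sigma'\in\Gamma\Sigma$ has $\rho(g',\Sigma')\le21b\rho_1$.
\end{quote}
If not, by compactness and Lemma \ref{lem:finite}, the $m$-sphere of some frame in $R(F)$ would lie in two distinct translates of $\Sigma$. Their intersection is closed, by Proposition \ref{prop:closed}, and it has smaller dimension than $\Sigma$. So its orbit is in $\cJ$, which is impossible.

\head{2. Leaving $\Sigma$.}
By (\ref{eq:stay}) and (\ref{eq:rho2}), there is a path from $g_i$ in $R(F_i)$ along which $\rho(\cdot,\Sigma)$ at least doubles at each step. Stop when it first reaches $\rho_1$. By (\ref{eq:rho1}), its final value is at most $21b\rho_1$, and the number of steps tends to infinity with $i$.

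Translate these paths by $\Gamma$, and pass to a subsequence, so that their endpoints converge to a frame $g'$. By Lemma \ref{lem:finite}, we may assume $\Sigma$ is always translated to the same sphere $\Sigma_1$. Taking limits of the preceding steps as well, we obtain a path $(g'_{-n})_{n\ge0}$ in $R(F)$ that ends at $g'$. Thus $\Gamma g'\in W(F)$ and $S_m(g')\in Y$, and
\[
 \rho_1\le\rho(g',\Sigma_1)\le21b\rho_1,\qquad\rho(g'_{-n},\Sigma_1)\to0\ \text{ as }n\to\infty .
\]

Let $f\in I(\Sigma_1)$, and write $f^{g'}|_{\R^m}=p_0+p_1\cdot z+p_2|z|^2$. In the frame $g'_{-n}$ this polynomial becomes
\[
 b^{-n}p_0+p_1\cdot(z-s)+b^np_2|z-s|^2,\qquad|s|\le4 .
\]
It tends to zero, so $p_1=0$ and $p_2=0$. Since $\rho(g',\Sigma_1)>0$, we have $p_0\ne0$ for some $f$. It follows that
\begin{equation}
\label{eq:tangent}
 S_m(g')\cap\Sigma_1=\{g'(\infty)\},\quad\text{and}\quad\rho(g'n_t,\Sigma_1)=\rho(g',\Sigma_1)\ \text{ for }t\in\R^m .
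\end{equation}

\head{3. A non-isolated limit.}
Choose $t_i\to\infty$ in $\R^m$ with $\Gamma g'n_{t_i}\in W(F)$, and $\gamma_i\in\Gamma$ such that $\gamma_ig'n_{t_i}\to g''\in R(F)$. By (\ref{eq:tangent}) and Lemma \ref{lem:finite}, we may assume $\gamma_i\Sigma_1=\Sigma_2$ for all $i$. Then
\[
 \rho_1\le\rho(g'',\Sigma_2)\le21b\rho_1 .
\]
The sphere $\gamma_iS_m(g')$ meets $\Sigma_2$ only at $\gamma_ig'(\infty)$. By Lemma \ref{lem:marked}, we may assume these points are distinct, so the spheres are distinct too. They belong to $Y$ and converge to $S''=S_m(g'')$. Thus $S''$ is not isolated in $Y$.

Finally, suppose $\langle S''\rangle$ is singular. Its orbit is not in $\cJ$, since $F(g'')<\infty$. So a translate of $\langle S''\rangle$ contains $S$, and hence contains $\Sigma$. By the maximality of $\dim\Sigma$, we have $\langle S''\rangle\in\Gamma\Sigma$. But $\rho(g'',\langle S''\rangle)=0$, so $\langle S''\rangle\neq\Sigma_2$. This contradicts $(*)$. Therefore $S''$ is regular.
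\qed

\section{Closures of planes}
\label{sec:proof}

We can now prove the results on acylindrical manifolds stated in the Introduction. They all follow from:

\begin{theorem}
\label{thm:key}
Let $\Gamma$ be a group with a crossing structure, and let $S_i$ be an escaping sequence of $m$-spheres. Then $Y=\limsup\Gamma S_i$ contains every $m$-sphere that meets $\Lambda$ in at least two points.
\end{theorem}

\head{Proof.}
We use downward induction on $m$. The case $m=d$ is trivial, so assume $m<d$. Write $e=e_{m+1}$ for the next coordinate vector.

\head{1. A slab of parallel spheres.}
Let $Y'$ be the set of non-isolated points of $Y$. It is closed and $\Gamma$-invariant, and it contains a regular sphere by Theorem \ref{thm:exit}. Apply Theorem \ref{thm:thick} to a robust frame of this sphere, and keep only the frames of the resulting set whose $m$-spheres are in $Y'$. Since steps along a path do not change the sphere, we obtain an $m$-thick set $W$ of frames whose $m$-spheres are regular and belong to $Y'$.

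By compactness of $W$, there is an $\eta>0$ such that $g(\R^m+v)$ is crossing whenever $\Gamma g\in W$ and $|v|\le\eta$. Apply Theorem \ref{thm:segment} with $j=m$, and rotate the coordinates normal to $\R^m$. We obtain a frame $g$ and an open interval $I\neq\emptyset$, such that $S_m(g)$ is regular, and the spheres
\[
 g(\R^m+te),\qquad t\in I,
\]
are crossing and belong to $Y$. The sphere $S_{m+1}(g)$ is regular, since it contains $S_m(g)$.

\head{2. A complete family.}
Apply (R2) to $gn_{te}$, for some $t\in I$, with $r$ small. We get a frame $g_1\in R_m\subset R_{m+1}$ such that $S_{m+1}(g_1)=S_{m+1}(g)$, and $g_1(\R^m+te)\in Y$ for $|t|\le5$.

Now follow the path from $g_1$ given by Theorem \ref{thm:thick} in dimension $m+1$. By (\ref{eq:path}), its $n$th frame has the same property for $|t|\le b^n$. Passing to an accumulation point, we find a frame $g_2$ such that $S_{m+1}(g_2)$ is regular, and
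\begin{equation}
\label{eq:pencil}
 g_2(\R^m+te)\in Y\quad\text{for all }t\in\R .
\end{equation}
The set of frames satisfying (\ref{eq:pencil}) is closed. It is invariant under $\Gamma$ on the left, and under the maps $z\mapsto u+rz$, $u\in\R^{m+1}$, $r>0$, on the right.

\head{3. Induction.}
Let $\xi\in\Lambda$ be a generic point, and let $S$ be an $(m+1)$-sphere through $\xi$ and another point of $\Lambda$. The constant sequence $S_{m+1}(g_2)$ is escaping. So by induction, there are $\gamma_i\in\Gamma$ with $\gamma_iS_{m+1}(g_2)\to S$.

The maps $z\mapsto u+rz$ act transitively on the hull of $\R^{m+1}\cup\{\infty\}$. So we can multiply $\gamma_ig_2$ on the right by such maps to obtain a bounded sequence of frames. A limit $g_3$ of this sequence satisfies (\ref{eq:pencil}), and $S_{m+1}(g_3)=S$. The spheres $g_3(\R^m+te)$ cover $S$, so one of them passes through $\xi$. Lemma \ref{lem:generic} completes the proof.
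\qed

We return to the setting of an acylindrical manifold $M$.

\begin{cor}
\label{cor:key}
Let $S_i$ be a sequence of crossing $m$-spheres. Let $\Sigma$ be a closed sphere of least dimension such that infinitely many $S_i$ lie in translates of $\Sigma$. Then $\limsup\Gamma S_i$ contains every $m$-sphere in $\Sigma$ that has two points in the limit set of $\Gamma_\Sigma$. In particular it contains $\cC^\circ_m(\Sigma)$.
\end{cor}

\head{Proof.}
We may assume $S_i\subset\Sigma$ for all $i$. By Proposition \ref{prop:closed}(3) and the choice of $\Sigma$, the sequence is escaping for $\Gamma_\Sigma$. Apply Theorem \ref{thm:key} and Lemma \ref{lem:span} to this group.
\qed

\head{Proof of Theorem \ref{thm:spheres}.}
Part (3) was proved in \S\ref{sec:closed}. For (1), the set $\Gamma\cdot\cC^\circ_m(\langle C\rangle)$ is closed in $\cC^\circ_m$ by Proposition \ref{prop:closed}(1). The orbit $\Gamma C$ is dense in it, by Corollary \ref{cor:key} for the constant sequence.

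For (2), let $X\subset\cC_m^\circ$ be closed and invariant. Let $\mathcal F$ be the countable set of closed spheres $\Sigma$ with $\cC^\circ_m(\Sigma)\subset X$. Suppose $X$ is not covered by finitely many of the sets $\Gamma\cdot\cC^\circ_m(\Sigma)$, $\Sigma\in\mathcal F$. Then we can choose $S_i\in X$ so that each of these sets contains only finitely many $S_i$. But the sphere provided by Corollary \ref{cor:key} belongs to $\mathcal F$. This is a contradiction.
\qed

\head{Proof of Theorem \ref{thm:main}.}
Let $P$ be the image of $\hull(C)$, and let $Q$ be the image of $\hull(\Sigma)$, where $\Sigma=\langle C\rangle$. Any point of $\hull(\Sigma)$ lies on the hull of an $m$-sphere in $\Sigma$ through two given limit points of $\Gamma_\Sigma$. So $Q\subset\overline P$ by Corollary \ref{cor:key}, and hence $\overline P=\overline Q$.

The spheres of a given dimension whose hulls meet a compact subset of $\HH^{d+1}-\bigcup\hull(E)$ form a compact family of crossing spheres. This family contains only finitely many translates of $\Sigma$. So $Q\cap M^\circ$ is properly immersed in $M^\circ$.
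\qed

\head{Proof of Corollary \ref{cor:hyper}.}
A hyperplane meets $M^*$ exactly when its boundary $C$ separates $\Lambda$. We claim this holds if and only if $C$ is crossing. If $C$ does not separate $\Lambda$, it bounds a ball in $\Omega$, so it is not crossing. Conversely, suppose $C\subset E\in\cE$. The complement of $E$ is connected, so it lies on one side of $C$. The other side then lies in the interior of $E$, and hence in $\Omega$.

Now either $\langle C\rangle=S^d$, and $P$ is dense in $M$; or $\langle C\rangle=C$. In the second case the preceding proof, with $M^*$ in place of $M^\circ$, shows that $P$ is closed in $M^*$.
\qed

\head{Proof of Theorem \ref{thm:equi}.}
If an open set misses infinitely many $P_i$, pass to a subsequence of these having constant dimension. Any point of $\HH^{d+1}$ lies on a plane of that dimension through two limit points. This contradicts Theorem \ref{thm:key}.
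\qed

\section{The quasifuchsian case}
\label{sec:qf}

In this section we prove Theorem \ref{thm:qf}. Let $M$ be quasifuchsian, with $\Omega=D_+\cup D_-$, and put $m=d-1\ge2$.

We define crossing spheres, shadows, spread frames and children as before, using $\cE=\{\overline D_+,\overline D_-\}$. An $m$-sphere is crossing if and only if it meets both $D_+$ and $D_-$. Since these sets are connected and have boundary $\Lambda$, this holds if and only if it separates $\Lambda$. Such a sphere meets $\Lambda$ in an infinite set.

Lemma \ref{lem:sep} now fails. The following statement takes its place.

\begin{lemma}
\label{lem:nodisk}
There is an $\eps\in(0,1/10)$ such that, for every $g\in G$, some point of $B^m$ is at distance more than $4\eps$ from $g^{-1}\Lambda$.
\end{lemma}

\head{Proof.}
Suppose not. The offending frames have base points near $\hull(\Lambda)$, so they are bounded modulo $\Gamma$. In the limit we find a frame with $g(B^m)\subset\Lambda$. Zooming in at the origin and taking another limit, we find an $m$-sphere $S\subset\Lambda$. Since $\Omega$ is dense, $D_+$ and $D_-$ lie on opposite sides of $S$. Then $\Lambda=\overline D_+\cap\overline D_-=S$, contrary to our assumption.
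\qed

Take $\kappa=\eps$. If two nearly equal balls of radius about $r$ were shadowed by $\overline D_+$ and $\overline D_-$ respectively, then a ball of radius $r/2$ would lie within $2\eps r$ of the limit set. So Lemma \ref{lem:shadow}(1) remains true. Parts (2) and (3) of that lemma follow as before. In particular the spread frames are compact modulo $\Gamma$.

\head{Flat frames.}
We say $g$ is {\em flat} if it maps the two closed half spaces of $\R^m$ bounded by $\R^{m-1}$ into $\overline D_+$ and $\overline D_-$ respectively. In this case $S_{m-1}(g)\subset\Lambda$, and $S_m(g)$ is crossing by Lemma \ref{lem:nodisk}. The flat frames are compact modulo $\Gamma$. They are preserved by right multiplication by the maps $z\mapsto u+rz$, $u\in\R^{m-1}$, $r>0$.

\begin{lemma}
\label{lem:flat}
Let $Y$ be a closed, $\Gamma$-invariant set of $m$-spheres, none of which has a flat frame. Then there are $c_0>0$ and $b_0\geq100/c_0$ such that the conclusion of Lemma \ref{lem:children} holds for all spread frames with $S_m(g)\in Y$.
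\end{lemma}

\head{Proof.}
Otherwise there are counterexamples with $c_0\to0$ and $b_0\to\infty$. As in the proof of Lemma \ref{lem:children}, the hyperplane $\Pi$ must meet $\frac32B^m$, and $E_+\ne E_-$. In the limit we obtain a frame, with $m$-sphere in $Y$, which maps the two sides of a hyperplane in $2B^m$ into $\overline D_+$ and $\overline D_-$. Rotate $\R^m$, zoom in at a point of this hyperplane, and take another limit. The result is a flat frame whose $m$-sphere is in $Y$.
\qed

\head{Proof of Theorem \ref{thm:qf}.}
Suppose $P$ is not closed in $M^*$. Then $\Gamma C$ accumulates at a crossing sphere. Let $Y$ be the closure of $\Gamma C$ in the space of $m$-spheres. We first find a set $W$ of frames, with crossing $m$-spheres, that satisfies the hypotheses of Theorem \ref{thm:segment}.

Suppose some sphere in $Y$ has a flat frame. Let $W$ be the set of all flat frames with $m$-sphere in $Y$. It is $(m-1)$-thick, for suitable $b$ and $c$. For $\Gamma g\in W$, the sphere $S_m(g)$ is a limit of translates of $C$. By hypothesis, none of them contains $S_{m-1}(g)\subset\Lambda$. So Theorem \ref{thm:segment} applies with $j=m-1$.

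Suppose instead that no sphere in $Y$ has a flat frame. By Lemma \ref{lem:flat}, the proof of Lemma \ref{lem:measure} applies to the spread frames with $m$-sphere in $Y$. The closed set $Y'$ of non-isolated points of $Y$ contains a crossing sphere, and this sphere has a spread frame. Let $W$ be the set of frames with $m$-sphere in $Y'$ at which a path of spread frames, infinite in the past, terminates. It is nonempty and $m$-thick. So Theorem \ref{thm:segment} applies with $j=m$.

In both cases, taking $\eta$ small, we obtain a frame $g$ and an open interval $I\neq\emptyset$ such that the spheres $g(\R^m+te_d)$, $t\in I$, are crossing and belong to $Y$. They cover an open subset of $S^d$ that meets $\Lambda$. So one of them passes through a generic point. By Lemma \ref{lem:generic}, $Y$ contains every $m$-sphere with two points in $\Lambda$. Hence $P$ is dense in $M$.
\qed

\end{document}
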